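# The variance of primes and divisor functions in arithmetic progressions below the square-root barrier

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the variance of the primes up to $x$ in arithmetic progressions, summed over moduli $Q/2<q\le Q$, is $\gg Qx\log x$ for $x^{4/9+\varepsilon}\le Q\le x^{1-\varepsilon}$. This is the order predicted by Hooley's conjecture. Such a bound was previously known only for $Q\ge x^{1/2+\varepsilon}$, even under the generalized Riemann hypothesis. We prove the corresponding bound for the divisor functions $d_\alpha$, for all complex $\alpha\notin\{2,1,0,-1,\dots\}$.

## 1. Introduction

For an arithmetic function $f$, put
$$V(x,q;f)=\sum_{a\bmod q}\Big|\sum_{\substack{n\le x\\ n\equiv a\ (q)}}f(n)-\frac1{\varphi(q/(a,q))}\sum_{\substack{n\le x\\ (n,q)=(a,q)}}f(n)\Big|^2 .$$
Let $d_\alpha(n)$ denote the Dirichlet coefficients of $\zeta(s)^\alpha$.

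### Previous results

Hooley conjectured that $V(x,q;\Lambda)\sim x\log q$, and this is expected throughout $x^\varepsilon\le q\le x$.

* On average over $q\le Q$, Montgomery and Hooley proved the conjecture for $Q\ge x(\log x)^{-A}$. Under GRH, Hooley [H] proved it for $Q\ge x^{1/2+\varepsilon}$.
* Harper and Soundararajan [HS] proved unconditionally that, for $\sqrt x\le Q\le x$,
$$\sum_{q\le Q}V(x,q;\Lambda)\ge(1-\varepsilon)Qx\big(\log(Q^2/x)-O(\log\log x)\big).$$
* For $Q\ge x^{1/2+\varepsilon}$ one has $\sum_{q\le Q}V(x,q;d_\alpha)\gg Qx(\log x)^{|\alpha|^2-1}$. This is proved in [HS] for integers $\alpha\ge2$, and by Mastrostefano [Ma] for all complex $\alpha\notin\{1,0,-1,\dots\}$.
* For $d_k$, Keating, Rodgers, Roditty-Gershon and Rudnick [KRRR] conjectured an asymptotic formula for $Q\ge x^{1/k+\varepsilon}$. Rodgers and Soundararajan [RS] proved a smoothed form of it for $Q\ge x^{k/(k+2)+\varepsilon}$, and under GRH for $Q\ge x^{1/2+\varepsilon}$.

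All these results stop at $Q=\sqrt x$. Below this point the minor arcs of [HS, Ma] are empty. Moreover, $\sum_{q\le Q}V(x,q;f)$ is a Hermitian form of rank at most $Q^2$ in $\lfloor x\rfloor$ variables, so for $Q=o(\sqrt x)$ it vanishes on a subspace of almost full dimension. The same barrier restricts the pair correlation of zeros of Dirichlet $L$-functions to Fourier support $(-2,2)$ in [CLLR].

### New results

**Theorem 1.** *Let $\varepsilon>0$, let $x$ be sufficiently large, and let $x^{4/9+\varepsilon}\le Q\le x^{1-\varepsilon}$. Then*
$$\sum_{Q/2<q\le Q}\ \sum_{\substack{a\bmod q\\(a,q)=1}}\Big|\psi(x;q,a)-\frac1{\varphi(q)}\sum_{\substack{n\le x\\(n,q)=1}}\Lambda(n)\Big|^2\gg_\varepsilon Qx\log x .$$

**Theorem 2.** *Let $\alpha\in\mathbb C\setminus\{2,1,0,-1,-2,\dots\}$. In the same range, with $x$ large in terms of $\alpha$ and $\varepsilon$,*
$$\sum_{Q/2<q\le Q}V(x,q;d_\alpha)\gg_{\alpha,\varepsilon}Qx(\log x)^{|\alpha|^2-1}.$$

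To my knowledge these are the first lower bounds of the expected order for $Q\le x^{1/2-\varepsilon}$, with or without GRH. Together with [HS, Ma], they give the same bounds for the sums over $q\le Q$ whenever $x^{4/9+\varepsilon}\le Q\le x$.

The value $\alpha=2$ must be excluded, because $V(x,q;d_2)\ll q\sqrt x$ for $x^{1/4+\varepsilon}\le q\le x^{1/2-\varepsilon}$ by Lau and Zhao [LZ]. We do not obtain asymptotic formulae, and we do not treat negative integers $\alpha$.

Besides classical tools, we use one recent theorem, and only in Lemma 8.

> **(Z)** (OpenAI [O, Theorem 1.1].) No Dirichlet $L$-function, including $\zeta(s)$, vanishes in $\Re s>7/8$.

Any fixed zero-free half-plane $\Re s>\Theta$ with $\Theta<1$ would give the same theorems. We do not use the recently announced proof of GRH (see [A]).

### Outline

As in [FG, HS], we apply Cauchy–Schwarz against a test vector. Ours is built from the fractions $h\bar d/q$, with $h$ small and $d\approx x/Q$ weighted by a sequence $\lambda_d$. Poisson summation in $q$ gives a main term made of Ramanujan sums. When $Q<\sqrt x$ it also gives Kloosterman sums to the moduli $d$, for which the large sieve is too weak by a power of $x$.

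We show that one gains a power if $\lambda$ is orthogonal to the major arcs (§§2–4). After the reduction in §5, we construct such a $\lambda$ that still correlates with the main term (§§6–7).

## 2. Preliminaries

Fix $0<\varepsilon<1/100$ and $f\in\{\Lambda,d_\alpha\}$. All constants may depend on these. Let $\eta>0$ be a small constant, chosen last, and let $x\ge x_0(\eta)$. All parameters and sequences have size $x^{O(1)}$.

A quantity is *negligible* if it is $O_{A,\eta}(x^{-A})$ for every $A$, and we omit negligible terms. We write $X\lessapprox Y$ if $X\ll_\eta x^{C\eta}Y$ with $C$ independent of $\eta$. In bounds for $i$-th derivatives the implied constant may depend on $i$, but $C$ may not.

For a sequence $\gamma$, let $\|\gamma\|$ be its $\ell^2$ norm and let $\hat\gamma(\theta)=\sum\gamma_ne(n\theta)$. A star restricts a sum to reduced residues or to primitive characters. We write $S(a,b;c)$ for the Kloosterman sum and $c_d(n)=S(0,n;d)$ for the Ramanujan sum.

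We use the additive large sieve. Combined with Gallagher's lemma [G], it gives, for $T\ge1$,
$$\sum_{r\le R}\ \sideset{}{^*}\sum_{a\bmod r}\int_{-T}^T\Big|\sum_{n\le N}\gamma_ne(an/r)n^{it}\Big|^2dt\ll(R^2T+N)\|\gamma\|^2. \tag{1}$$

A smooth function $\Phi$ supported on $y\asymp Y$ has *frequency* $T\ge1$ if $(y\frac{d}{dy})^i\Phi\ll_i x^{O(1)}T^i$ for all $i$. By Mellin inversion,
$$\Phi(y)=\int_{|t|\le x^\eta T}\tilde\Phi(t)y^{it}dt,\qquad |\tilde\Phi(t)|\le\int|\Phi|\frac{dy}y,\qquad\int|\tilde\Phi|^2dt\le\int|\Phi|^2\frac{dy}y. \tag{2}$$
Let $\varrho$ be a fixed smooth function supported in $[1/4,4]$ and equal to $1$ on $[1/2,2]$. A function evaluated only on $[Y/2,2Y]$ may be multiplied by $\varrho(y/Y)$ before we apply (2).

**Definition.** A sequence $\lambda$ supported on $[D,2D]$ is *$P$-balanced* if $\sum_d\lambda_de(ad/r)d^{it}$ is negligible for all integers $a$ and $r\ge1$ and all real $t$ with $r(1+|t|)\le P$. For $P<1$ the condition is empty.

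Expanding periodic functions in additive characters and using (2) gives two properties.

**(B1)** The sequence $\lambda^{[g]}_d=\lambda_{gd}$ on $[D/g,2D/g]$ is $(P/g)$-balanced. Also $\sum_g\|\lambda^{[g]}\|^2\lessapprox\|\lambda\|^2$, by the divisor bound.

**(B2)** Multiplying $\lambda_d$ by a function of period $r$ and a function of frequency $T$ gives a $P/(2x^\eta rT)$-balanced sequence. In particular, its sum is negligible if $2x^\eta rT\le P$.

Put $\mathcal V_\lambda(j,t)=\sum_{a\bmod j}\big|\sum_{d\equiv a\,(j)}\lambda_dd^{it}\big|^2$.

**Lemma 3.** *If $\lambda$ is $P$-balanced on $[D,2D]$ and $J,T\ge1$, then*
$$\sum_{j\le J}\int_{-T}^T\mathcal V_\lambda(j,t)\,dt\lessapprox T(J+D/P)\|\lambda\|^2 .$$

*Proof.* By Parseval's identity modulo $j$, the left side is
$$\lessapprox\sum_{r\le J}\frac1r\ \sideset{}{^*}\sum_{a\bmod r}\int_{-T}^T\Big|\sum_d\lambda_de(ad/r)d^{it}\Big|^2dt .$$
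The terms with $r\le P/2T$ are negligible. By (1), a dyadic block $r\asymp R$ with $P/T\ll R\ll J$ contributes $\ll(RT+D/R)\|\lambda\|^2$. ∎

## 3. Two estimates for sums of Kloosterman sums

In this section $\lambda$ is $P$-balanced on $[D,2D]$, where $D\ge1/2$, and $K,M\ge1$ satisfy $KM\lessapprox D^2$.

**Lemma 4.** *For arbitrary sequences $\beta,\gamma$,*
$$\Big|\sum_d\sum_{|k|\le K}\sum_{m\le M}\lambda_d\gamma_k\beta_mS(k,m;d)\Big|^2\lessapprox\|\lambda\|^2\|\gamma\|^2\|\beta\|^2\Big(MD+\frac{D^3}P+\frac{D^4}M\Big).$$

The large sieve gives $D^3$ in place of the last factor. The passage to a smaller modulus in the proof is in the spirit of Iwaniec and Li [IL].

*Proof.* Take a Schwartz function $W\ge0$, with $W\ge1$ on $[0,1]$, whose Fourier transform $\mathcal FW$ is supported in $[-1,1]$. Apply Cauchy–Schwarz in $m$, insert $W(m/M)$, and use Poisson summation. The left side is at most $M\|\beta\|^2$ times
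$$\sum_{d_1,d_2}\lambda_{d_1}\overline{\lambda_{d_2}}\sum_{a_1,a_2}\hat\gamma\Big(\frac{\bar a_1}{d_1}\Big)\overline{\hat\gamma\Big(\frac{\bar a_2}{d_2}\Big)}\,\mathcal FW\Big(\frac{Mj}{d_1d_2}\Big),\qquad j=a_2d_1-a_1d_2. \tag{3}$$
Here $a_i\in\mathbb Z$ is coprime to $d_i$, and the pair $a_1,a_2$ is taken modulo the simultaneous translation $a_i\mapsto a_i+d_i$. Only $|j|\le J:=4D^2/M$ contribute.

If $j=0$, then $d_1=d_2$ and $a_1=a_2$. These terms contribute $\ll(D+K)\|\lambda\|^2\|\gamma\|^2$ to (3). This is acceptable because $MK\lessapprox D^2\ll MD+D^4/M$.

Let $j\ne0$. There is a unique matrix $A=\left(\begin{smallmatrix}a_2&*\\ d_2&c\end{smallmatrix}\right)\in SL_2(\mathbb Z)$ such that
$$\binom{a_1}{d_1}=A\binom uj\quad\text{with }0\le u<|j|.$$
Thus the terms with this $j$ correspond bijectively to reduced residues $u\bmod j$ together with coprime pairs $d_2,c$, where $d_1=ud_2+jc$.

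We have $c\equiv\bar a_2\pmod{d_2}$. Complete $\binom uj$ to $B=\left(\begin{smallmatrix}u&*\\ j&\bar u\end{smallmatrix}\right)\in SL_2(\mathbb Z)$. The lower right entry of $AB$ is $(\bar ud_1-d_2)/j$, and it is congruent to $\bar a_1$ modulo $d_1$. So, with $y=d_1/d_2$,
$$\frac{\bar a_1}{d_1}\equiv\frac{\bar u-1/y}j,\qquad\frac{\bar a_2}{d_2}\equiv\frac{y-u}j\pmod1 .$$
Define
$$\Gamma_{j,u}(y)=\varrho(y)\,\hat\gamma\Big(\frac{\bar u-1/y}j\Big)\overline{\hat\gamma\Big(\frac{y-u}j\Big)}.$$
After we remove the condition $(d_2,c)=1$ by Möbius inversion, the terms $j\neq0$ of (3) become
$$\sum_g\mu(g)\sum_{0<|j|\le J}\ \sideset{}{^*}\sum_{u\bmod j}\ \sum_{d_1\equiv ud_2\,(j)}\lambda^{[g]}_{d_1}\overline{\lambda^{[g]}_{d_2}}\;\Gamma_{j,u}\Big(\frac{d_1}{d_2}\Big)\mathcal FW\Big(\frac{Mj}{g^2d_1d_2}\Big). \tag{4}$$

The function $\Gamma_{j,u}$ has frequency $1+K/|j|\lessapprox J/|j|$. By (2) and Parseval's identity,
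$$\sideset{}{^*}\sum_{u\bmod j}\sup_t|\tilde\Gamma_{j,u}(t)|\ll\sum_{u\bmod j}\int_{-4}^4\Big|\hat\gamma\Big(\frac{u+y}j\Big)\Big|^2dy\ll|j|\,\|\gamma\|^2 .$$
The last factor in (4) is a bounded function of $d_1d_2$ of frequency $1$.

Expand both factors by (2), with Mellin variables $t$ and $t'$. Since $u$ is a unit modulo $j$, the resulting sum over $d_1,d_2$ has modulus at most
$$\mathcal V_{\lambda^{[g]}}(|j|,t+t')+\mathcal V_{\lambda^{[g]}}(|j|,t-t'),$$
which does not depend on $u$. Hence (4) is
$$\lessapprox\|\gamma\|^2\sum_g\sum_{j\le J}j\int_{|t|\lessapprox J/j}\mathcal V_{\lambda^{[g]}}(j,t)\,dt\lessapprox J(J+D/P)\|\gamma\|^2\|\lambda\|^2,$$
by (B1) and Lemma 3 on dyadic ranges of $j$. Multiplying by $M\|\beta\|^2$ completes the proof. ∎

**Lemma 5.** *Let $T\ge1$. For $|k|\le K$ let $\gamma_k(v)$ be smooth and supported in $(0,M]$, with $\gamma_k^{(i)}\lessapprox(T/M)^i$ for $i\ge0$ and $\int|\gamma_k'|\lessapprox1$. Then*
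$$\Big|\sum_d\sum_{|k|\le K}\sum_m\lambda_d\gamma_k(m)S(k,m;d)\Big|^2\lessapprox KM\|\lambda\|^2D^3\Big(\frac1M+\frac1P\Big)\Big(1+\frac{T^2}M\Big).$$

*Proof.* If $D\le1$, then $KM\lessapprox1$ and the bound is trivial. Let $D>1$ and put $E=D/M$. Write
$$\gamma_k^\vee(\xi)=\int\gamma_k(v)e(v\xi)\,dv\lessapprox|\xi|^{-1}.$$
By Poisson summation in $m$, the sum equals
$$\sum_d\lambda_d\sum_{(j,d)=1}\sum_k\gamma_k^\vee(j/d)\,e(k\bar j/d).$$
We may restrict to $0<|j|\lessapprox TE$. Consider a dyadic block $J\le|j|<2J$. Since $\bar j/d\equiv-\bar d/j+1/(jd)\pmod 1$, the block equals
$$\sum_j\ \sideset{}{^*}\sum_{a\bmod j}\ \sum_{d\equiv a\,(j)}\lambda_d\Gamma_{j,a}(d),\qquad\Gamma_{j,a}(y)=\varrho\Big(\frac yD\Big)\sum_k\gamma_k^\vee\Big(\frac jy\Big)e\Big(-\frac{k\bar a}j+\frac k{jy}\Big).$$
The function $\Gamma_{j,a}$ has frequency $\lessapprox J/E+E/J$. By (2), Cauchy–Schwarz and Lemma 3, the squared modulus of the block is
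$$\lessapprox I\cdot\Big(\frac JE+\frac EJ\Big)\Big(J+\frac DP\Big)\|\lambda\|^2,\qquad I=\sum_{j,a}\int|\Gamma_{j,a}(y)|^2\frac{dy}y. \tag{5}$$

*Case $J\le E$.* We have
$$|\Gamma_{j,a}(y)|^2\ll M\int_0^M\Big|\sum_k\gamma_k(v)e(k\theta)\Big|^2dv,\qquad\theta=-\frac{\bar a}j+\frac1{jy}.$$
Here $dy/y\ll DJ\,|d\theta|$, and $\theta$ lies within $O(1/DJ)$ of $-\bar a/j$. These arcs have bounded overlap because $J\le D$. Parseval's identity gives $I\lessapprox M^2DJK$. So (5) is $\lessapprox KMD^2(E+D/P)\|\lambda\|^2$, as required.

*Case $J>E$.* Substitute $\xi=j/y$, so that $|\xi|\asymp J/D$. For fixed $\xi$, the factor $e(k\xi/j^2)$ can be removed by partial summation, since $K|\xi|/j^2\lessapprox1$. The large sieve then gives $I\lessapprox(K+J^2)K(D/J)^2$. So (5) is
$$\lessapprox KM^2(K+J^2)(E+D/P)\|\lambda\|^2 .$$
This suffices, since $K+J^2\lessapprox(D^2/M)(1+T^2/M)$. ∎

## 4. Kloosterman sums against $\Lambda$ and $d_\alpha$

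From now on $x^{4/9+\varepsilon}\le Q\le x^{1-\varepsilon}$, and
$$z=x^{1/9},\qquad L=x/Q^2\le x^{1/9-2\varepsilon},\qquad P=x^{-\varepsilon}(x/Q)^{2/5}.$$
Since $x/Q=(xL)^{1/2}$, we have
$$L^2/P\le x^{-2\varepsilon},\qquad L/P\le x^{-1/9}. \tag{6}$$
Let $\zeta_z(s)=\prod_{p\le z}(1-p^{-s})^{-1}$. Call a smooth function $U$ *admissible* if it is supported in $[x/z,x]$, with $U^{(i)}\lessapprox(z/x)^i$ for $i\ge0$ and $\int|U'|\lessapprox1$.

**Proposition 6.** *Let $a(n)$ be the coefficients of $\zeta(s)^\nu\zeta_z(s)^\tau$, for a fixed integer $\nu\ge0$ and fixed $\tau\in\mathbb C$. Let $U$ be admissible and let $x/Q\le D\lessapprox x/Q$. Let $\lambda$ be $P$-balanced on $[D,2D]$, with $\|\lambda\|^2\lessapprox D$. If $|\kappa_l|\le1$ and $L_1\lessapprox L$, then*
$$\sum_d\sum_{0<|l|\le L_1}\sum_n\lambda_d\kappa_l\,a(n)U(n)S(l,n;d)\lessapprox x^{1-\varepsilon}D .$$

*Proof.* **Step 1: decomposition.** We write $a(n)U(n)$ as a linear combination (a sum or an integral), of total mass $\lessapprox1$, of convolutions $\sum_{bm=n}c(b,m)$. Each will be supported on $b\le B$ and $m\le M$ with $BM\ll x$, and will be of one of two types.

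* *Type I:* $M\gg z^2$, and each $c(b,\cdot)$ satisfies the hypotheses on $\gamma_k$ in Lemma 5 with $T=z$.
* *Type II:* $x/z^2\ll M\ll x/z$, and $c(b,m)=\beta'_b\beta_m$ with $\beta'_b,\beta_m\lessapprox1$.

We have $\tilde U(t)\lessapprox\min(1,|t|^{-1},z^2t^{-2})$, so $\int|\tilde U|\lessapprox1$. Hence Mellin inversion separates the variables in $U(bm)$ when needed.

Write $n=n_0m_1\cdots m_\nu$, where $n_0$ has no prime factor above $z$ and carries the weight $d_\tau(n_0)$.

Suppose first that $n_0\le z$. Localize all variables dyadically, using a smooth partition of unity for the $m_i$. If some $m_i$ has size at least $z^2$, we have Type I. Otherwise some subproduct $b$ has size in $[z,z^2]$: either a single variable does, or all variables have size at most $z$ and a partial product does. This gives Type II.

Suppose now that $n_0>z$. Let $P^+$ and $P^-$ denote the largest and least prime factors, with $P^-(1)=\lfloor z\rfloor+1$. There is a unique factorization $n_0=bn_1$ with
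$$z<b\le zP^+(b),\qquad P^+(b)\le P^-(n_1).$$
In particular $b\le z^2$.

If $P^+(b)<P^-(n_1)$, then $d_\tau(n_0)=d_\tau(b)d_\tau(n_1)$. If both equal $p$ and $p^i\,\|\,n_1$, then $d_\tau(n_0)=d_\tau(bp^i)d_\tau(n_1/p^i)$. For each of the $O(\log x)$ values of $i$, this is again a function of $b$ times a function of $n_1$. The relation $<$ or $=$ between the integers $P^+(b)$ and $P^-(n_1)$ is detected by a Fourier integral of mass $O(\log x)$. Splitting $b$ dyadically gives Type II.

**Step 2: moving $b$ to the other argument.** Selberg's identity and its Möbius inverse are
$$S(u,v;d)=\sum_{g\mid(u,v,d)}g\,S\Big(1,\frac{uv}{g^2};\frac dg\Big),\qquad S(1,uv;d)=\sum_{g\mid(u,v,d)}\mu(g)\,g\,S\Big(\frac ug,\frac vg;\frac dg\Big).$$
Apply the first to $S(l,bm;d)$. Write $g=g_1g_2$ with $g_1=(g,b)$, so that $g\mid bm$ if and only if $g_2\mid m$. Then apply the second with $u=(l/g)(b/g_1)$ and $v=m/g_2$, calling the new divisor $g_3$. With $G=g_1g_2g_3$, our sum becomes
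$$\sum_{g_1,g_2,g_3}\mu(g_3)\,G\sum_{d,k,m}\lambda^{[G]}_d\gamma_k(m)S(k,m;d),\qquad\gamma_k(v)=\sum_{\substack{lb=g_1Gk\\ g_1g_2\mid l,\ (b,g_1g_2)=g_1}}\kappa_l\,c(b,g_2g_3v).$$
Here $m\le M'=M/(g_2g_3)$ and $0<|k|\le K'=L_1B/(g_1G)$. Thus
$$M/G\le M'\le M,\qquad K'M'\lessapprox xL/G^2\le(D/G)^2 .$$
The inner sum is empty unless $K',M'\ge1$ and $G\le 2D$.

**Step 3: estimation.** Apply Lemma 5 or Lemma 4 with parameters $D/G$, $P/G$, $K'$, $M'$. Each term of the outer sum is $\lessapprox G^{-1/2}\|\lambda^{[G]}\|D^{5/2}\delta^{1/2}$, where
$$\delta=\frac1M+\frac1P\quad\text{(Type I)},\qquad\delta=\frac M{D^2}+\frac1P+\frac DM\quad\text{(Type II)}.$$
By Cauchy–Schwarz and (B1), the total is $\lessapprox D^3\delta^{1/2}\lessapprox xD(L^2\delta)^{1/2}$.

In Type I we have $L^2/M\ll x^{-4\varepsilon}$. In Type II we have
$$\frac{L^2M}{D^2}\le\frac{LM}x\ll x^{-2\varepsilon},\qquad\frac{L^2D}M\lessapprox L^{5/2}x^{1/2-7/9}\le x^{-5\varepsilon}.$$
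With (6), this gives $L^2\delta\lessapprox x^{-2\varepsilon}$ in both cases. ∎

To apply the proposition to $f$, we use identities of Linnik's type (compare [DT]). The Dirichlet series $Y=\zeta/\zeta_z-1$ is supported on $n>z$, so $Y^9$ is supported on $n>x$. Hence, for the coefficients with $n\le x$,
$$\zeta^\alpha=\zeta_z^\alpha\sum_{j=0}^8\binom\alpha jY^j,\qquad\log(\zeta/\zeta_z)=\sum_{j=1}^8\frac{(-1)^{j-1}}jY^j. \tag{7}$$

Fix an admissible $U_0$ with $0\le U_0\le1$ that equals $1$ on $[2x/z,\,x-x/z]$. Regard $f$ as supported on $n\le x$. Put $f_1=fU_0$, except that for $f=\Lambda$ we also delete the powers of primes $p\le z$.

By (7), **Proposition 6 holds with $f_1(n)(n/x)^i$ in place of $a(n)U(n)$, uniformly for $0\le i\le\log x$.** For $f=\Lambda$, the factor $\log n$ is absorbed into $U$.

The bound $|c_d(n)|\le(d,n)$ gives, for $d\le x^{3/5}$ and $r\le x$,
$$\|f-f_1\|^2\lessapprox\frac xz,\qquad\sum_n|(f-f_1)(n)c_d(n)|\lessapprox\frac xz,\qquad\sum_n|f(n)c_r(n)|\lessapprox x. \tag{8}$$

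## 5. From the variance to Ramanujan sums

Put $\mathbf V=\sum_{Q/2<q\le Q}V(x,q;f)$ and $H=x^\eta$. For $h\le H$ let $D_h=100hx/Q$, so that $x^\varepsilon\le D_h\le x^{3/5}/2$. Fix a nonzero smooth $\Psi\ge0$ compactly supported in $(1/2,1)$, and define
$$\Omega(u)=\int\Psi(\xi)e(u/\xi)\,d\xi,\qquad G_h(d)=\sum_{n\le x}f(n)c_d(n)\,\Omega\Big(\frac{nh}{dQ}\Big).$$

**Proposition 7.** *For each $h\le H$, let $\lambda^h$ be supported on integers in $[D_h,2D_h]$ coprime to $h$. Suppose that $\lambda^h$ is $x^{5\eta}P$-balanced and that $\|\lambda^h\|^2\lessapprox D_h$. Put*
$$\mathcal M=\sum_{h\le H}\sum_d\frac{\lambda^h_d\,G_h(d)}{hd},\qquad\mathcal N=\sum_{h\le H}\frac{\|\lambda^h\|^2}{h^2}.$$
*Then $|\mathcal M|\ll(\mathcal N\,\mathbf V)^{1/2}+x^{1-\varepsilon/2}$.*

*Proof.* The term subtracted in $V(x,q;f)$ is an average over the action of $(\mathbb Z/q\mathbb Z)^\times$. This averaging commutes with the finite Fourier transform. So, as in [HS, §2],
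$$qV(x,q;f)=\sum_{a\bmod q}|E(q,a)|^2,\qquad E(q,a)=\hat f\Big(\frac aq\Big)-\frac1{\varphi(r)}\sum_nf(n)c_r(n),\quad r=\frac q{(a,q)}.$$
Define
$$v(q,a)=\sum_{h\le H}\frac1h\sum_{d:\ ad\equiv h\,(q)}\lambda^h_d,\qquad\mathcal T=\sum_q\Psi\Big(\frac qQ\Big)\sum_{a\bmod q}E(q,a)v(q,a).$$
Since $(h,d)=1$, the congruence $ad\equiv h$ holds exactly when $(d,q)=1$ and $a\equiv h\bar d$. In that case $(a,q)=(h,q)\le H$.

By Cauchy–Schwarz it suffices to prove
$$\sum_q\Psi(q/Q)\sum_a|v(q,a)|^2\ll Q\mathcal N \tag{9}$$
and
$$\mathcal T-Q\mathcal M\lessapprox Qx^{1-\varepsilon}. \tag{10}$$

**Proof of (9).** The congruence says that $(h:d)=(a:1)$ in $\mathbb P^1(\mathbb Z/q\mathbb Z)$. By positivity we may extend the sum over $a$ to the whole projective line. Two coprime pairs define the same point exactly when $q$ divides their determinant. So the left side of (9) is at most
$$\sum_{h_1,h_2,d_1,d_2}\frac{\lambda^{h_1}_{d_1}\overline{\lambda^{h_2}_{d_2}}}{h_1h_2}\sum_{q\mid h_1d_2-h_2d_1}\Psi(q/Q).$$
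The determinant vanishes only if $h_1=h_2$ and $d_1=d_2$. These terms give $O(Q\mathcal N)$.

In the other terms, switch to the complementary divisor, as in [H]: write $h_1d_2-h_2d_1=jq$, where $0<|j|\lessapprox L$. Fix $j,h_1,h_2,d_2$. Then $\lambda^{h_1}_{d_1}$ is summed against a function of period $|j|$ times $\Psi((h_1d_2-h_2d_1)/jQ)$, which has frequency $\lessapprox L/|j|$. By (B2) and (6), this sum is negligible.

**Proof of (10).** We first replace $E(q,a)$ by $\hat f_1(a/q)$.

We have
$$\sum_{(d,q)=1}\lambda^h_d=\sum_{g\mid q}\mu(g)\sum_d\lambda^h_{gd}\lessapprox D_hP^{-1/2},$$
because the terms $g\le P$ are negligible and Cauchy–Schwarz handles the rest. The denominator $r=q/(h,q)$ does not depend on $d$. By (8) and (6), the subtracted term in $E(q,a)$ therefore contributes $\lessapprox xQLP^{-1/2}\le Qx^{1-\varepsilon}$ to $\mathcal T$.

Each reduced fraction arises at most $H$ times as $a/q$ with $(a,q)\le H$. By Cauchy–Schwarz, (9), the large sieve and (8), replacing $f$ by $f_1$ costs
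$$\lessapprox x^{1/2}\big((x+Q^2)x/z\big)^{1/2}\ll Qx^{1-\varepsilon}.$$

It remains to evaluate
$$\sum_{h\le H}\frac1h\sum_d\lambda^h_d\sum_nf_1(n)\sum_{(q,d)=1}\Psi(q/Q)\,e(nh\bar d/q).$$
Use $e(nh\bar d/q)=e(-nh\bar q/d)\,e(nh/dq)$, and apply Poisson summation to $q$ modulo $d$. Since $(h,d)=1$, the inner sum equals
$$\sum_{l\in\mathbb Z}S(-hl,n;d)\,I_l,\qquad I_l=\frac Qd\int\Psi(\xi)\,e\Big(\frac{nh}{dQ\xi}-\frac{lQ\xi}d\Big)d\xi .$$
By (8), the term $l=0$ contributes $Q\mathcal M$ with an error $\lessapprox Qx/z$.

Write $D=D_h$. Since $nh/dQ\le1/100$, integration by parts shows that the terms $|l|>x^\eta D/Q$ are negligible. In the remaining terms, substitute $\xi=du/D$ and expand in a Taylor series:
$$I_l=\frac QD\int_{1/4}^1\sum_{k\ge0}\frac1{k!}\Big(\frac{2\pi i}{100u}\Big)^k\Big(\frac nx\Big)^k\cdot\Psi\Big(\frac{du}D\Big)\Big(\frac Dd\Big)^{2k}\cdot e\Big(-\frac{lQu}D\Big)\,du .$$
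The terms $k>\log x$ are negligible. For fixed $u$ and $k\le\log x$, the variables $n,d,l$ are separated, and $\lambda^h_d\Psi(du/D)(D/d)^{2k}$ is $P$-balanced by (B2). Proposition 6, with $-hl$ in place of $l$, shows that the terms $l\ne0$ contribute $\lessapprox Qx^{1-\varepsilon}$. ∎

## 6. Construction of balanced sequences

Let $x^\varepsilon\le D\le x$. Let $\Xi$ be a smooth complex function supported in $[2/5,9/20]$, with $\Xi^{(i)}\ll_i1$. With $p_1,p_2$ denoting primes, define
$$\varpi(m)=\frac1{\log D}\sum_{p_1p_2=m}\Xi\Big(\frac{\log p_1}{\log D}\Big)\log p_1\log p_2-\Big(\int\Xi\Big)\mathbf 1_{m\text{ prime}}\log m .$$
Fix a nonzero smooth $W\ge0$ compactly supported in $(1,2)$. Given coefficients $\rho(s)\lessapprox1$, put
$$\lambda^\circ_d=W(d/D)\sum_{sm=d,\ s\le H}\rho(s)\varpi(m). \tag{11}$$
In this sum $s<D^{2/5}\le p_1<p_2$, so each $d$ has at most one representation.

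**Lemma 8.** *There is a $D^{2/5-\varepsilon}$-balanced sequence $\lambda$ on $[D,2D]$ with $\|\lambda-\lambda^\circ\|^2\lessapprox D^{1-\varepsilon/4}$.*

*Proof.* Let $R=D^{2/5-\varepsilon/2}$, and let $\mathfrak M_X$ be the set of $\theta\in\mathbb R/\mathbb Z$ such that $\operatorname{dist}(r\theta,\mathbb Z)\le R/X$ for some $1\le r\le R$. We shall prove
$$\int_{\mathfrak M_D}|\widehat{\lambda^\circ}(\theta)|^2d\theta\lessapprox D^{1-\varepsilon/4}. \tag{12}$$

**Deduction of the lemma from (12).** Let $\lambda'\in\ell^2(\mathbb Z)$ have Fourier transform $\widehat{\lambda^\circ}$ off $\mathfrak M_D$ and $0$ on $\mathfrak M_D$. Put $\lambda_d=W_1(d/D)\lambda'_d$, where $W_1$ is smooth, supported in $[1,2]$, and equal to $1$ on the support of $W$. Parseval's identity and (12) give the bound for $\|\lambda-\lambda^\circ\|$.

Let $r(1+|t|)\le D^{2/5-\varepsilon}$ and put $\Phi(y)=W_1(y/D)y^{it}$. Then
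$$\sum_d\lambda_de(ad/r)d^{it}=\int_{\mathbb R}\mathcal F\Phi(\xi)\,\widehat{\lambda'}(a/r+\xi)\,d\xi .$$
The integrand vanishes for $|\xi|\le R/rD$. The rest is negligible, because $\mathcal F\Phi(\xi)\ll_AD\big((1+|t|)/D|\xi|\big)^A$. So $\lambda$ is balanced as claimed.

**Reduction of (12) to character sums.** For $s\le H$ put $X=D/s$. The map $\theta\mapsto s\theta$ preserves Haar measure and sends $\mathfrak M_D$ into $\mathfrak M_X$. So it suffices to bound $\int_{\mathfrak M_X}|\hat b|^2$, where $b_m=W(m/X)\varpi(m)$.

For any sequence $\gamma$ on $[X,2X]$ and any $T\ge1$,
$$\int_{|\xi|\le T/X}|\hat\gamma(\xi)|^2d\xi\ll\frac1X\int_{|t|\le x^\eta T}\Big|\sum_m\gamma_mm^{-it}\Big|^2dt .$$
Indeed, pair $\hat\gamma$ with a unit vector $\phi\in L^2[-T/X,T/X]$ and apply (2) to $\Phi(y)=\varrho(y/X)\int\phi(\xi)e(y\xi)\,d\xi$. This function has frequency $T$, and $\int|\Phi|^2dy/y\ll1/X$.

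Apply this inequality around each reduced fraction $a/r$, with $T=R/r$. Every prime factor of every $m$ with $b_m\ne0$ exceeds $R$. We may therefore expand $e(am/r)$ in characters and replace each by its primitive character. The squared modulus of a Gauss sum is at most the conductor, so
$$\int_{\mathfrak M_X}|\hat b|^2\lessapprox\frac1D\sum_{r\le R}\ \sideset{}{^*}\sum_{\chi\bmod r}\int_{|t|\le x^\eta R/r}|\Pi(\chi,t)|^2dt,\qquad\Pi(\chi,t)=\sum_mb_m\chi(m)m^{-it}. \tag{13}$$

**Estimation of $\Pi$.** Let $\sigma(\chi,t)$ be the maximum of $1/2$ and the real parts of the zeros of $L(\cdot,\chi)$ with ordinate within $2x^\eta$ of $t$. By (Z), $\sigma(\chi,t)\le7/8$.

Suppose that $\Phi$ is supported on $y\asymp Y$, with $(y\frac d{dy})^i\Phi\ll_i1$, and that $|t'-t|\le x^\eta$. The explicit formula gives
$$\sum_p\chi(p)p^{-it'}\Phi(p)\log p-\mathbf 1_{r=1}\int\Phi(y)y^{-it'}dy\lessapprox Y^{\sigma(\chi,t)}. \tag{14}$$
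Apply (14) directly to the prime part of $\varpi$. In the other part, localize $p_1$ and $p_2$ smoothly and dyadically, separate $W(p_1p_2/X)$ by (2), and apply (14) to both factors.

If $r>1$ or $|t|>2x^\eta$, the integral terms in (14) are absent or negligible. Hence $\Pi(\chi,t)\lessapprox D^{\sigma(\chi,t)}$.

If $r=1$ and $|t|\le2x^\eta$, the products of the two integral terms add up to
$$\frac1{\log D}\iint\Xi\Big(\frac{\log y_1}{\log D}\Big)W\Big(\frac{y_1y_2}X\Big)(y_1y_2)^{-it}dy_1dy_2=\Big(\int\Xi\Big)\int W\Big(\frac yX\Big)y^{-it}dy .$$
This cancels the main term of the prime part. Since $p_1,p_2\ge D^{2/5}$, we get $\Pi\lessapprox D^{19/20}$, which contributes $\lessapprox D^{9/10}$ to (13).

Finally, Montgomery's density theorem [Mo, Theorem 12.2] implies, for $1/2\le\sigma\le1$ and $T\ge2$,
$$\sum_{r\le R'}\ \sideset{}{^*}\sum_{\chi\bmod r}N(\sigma,T,\chi)\ll(R'^2T)^{\frac52(1-\sigma)}(\log R'T)^{14}.$$
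Here $N(\sigma,T,\chi)$ counts the zeros with real part at least $\sigma$ and ordinate in $[-T,T]$. Splitting $r$ dyadically, we find that the pairs $(\chi,t)$ in (13) with $\sigma(\chi,t)\ge\sigma$ have total measure $\lessapprox R^{5(1-\sigma)}$. So the rest of (13) is
$$\lessapprox\max_{1/2\le\sigma\le7/8}D^{2\sigma-1}R^{5(1-\sigma)}=D^{1-5\varepsilon/16}.$$
This proves (12). ∎

## 7. The main term

We now choose $\Xi$ and $\rho$. We also define a number $Z$, an exponent $\beta>0$, multiplicative functions $F$ and $F^+$ on squarefree integers, and a bounded function $A(m)$ on the support of $\varpi$. Fix a smooth $\Xi_0\ge0$ supported in $[2/5,9/20]$, with $\int\Xi_0=1$.

**For $f=\Lambda$**, take
$$\Xi=\Xi_0,\qquad Z=\beta=1,\qquad F=\mu,\qquad F^+=1,\qquad A(m)=\mu(m).$$

**For $f=d_\alpha$**, let $\theta=\log(x/Q)/\log x\in[\varepsilon,5/9]$, and put
$$k(u)=(1-u\theta)^{\alpha-1}+(1-(1-u)\theta)^{\alpha-1},\qquad\Xi=\big(\Xi_0\,\overline{k'}\big)' .$$
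Then $\int\Xi=0$, so only $m=p_1p_2$ occurs in (11). The function $k$ is real-analytic on $(0,1)$. It is not constant, because
$$k''(1/2)=2\theta^2(\alpha-1)(\alpha-2)(1-\theta/2)^{\alpha-3}\ne0 .$$
By compactness in $\theta$,
$$-\int\Xi\,k=\int\Xi_0|k'|^2\gg1. \tag{15}$$
For squarefree $d$ put
$$F_d(w)=\prod_{p\mid d}\big(p-1-p(1-p^{-1-w})^\alpha\big).$$
With $C$ a large constant, take
$$Z=\frac{(\log x)^{\alpha-1}}{\Gamma(\alpha)}\neq0,\qquad\beta=|\alpha-1|^2,\qquad F(s)=F_s(0),\qquad F^+(p)=|\alpha-1|+Cp^{-4/5},$$
$$A(p_1p_2)=1+\alpha^2(1-\theta)^{\alpha-1}-\alpha\,k\Big(\frac{\log p_1}{\log D}\Big).$$

In both cases $|F|\le F^+$, and both $|F(p)|^2$ and $F^+(p)^2$ equal $\beta+O(p^{-4/5})$. We take $\rho(s)=\mu^2(s)\overline{F(s)}$.

Moduli with a large prime factor were used in [Ma] for the same purpose as in the next lemma.

**Lemma 9.** *Let $D=D_h$, and let $d=sm$ occur in (11). Uniformly for $0\le y\le x$,*
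$$\sum_{n\le y}f(n)c_d(n)=yZF(s)A(m)+O\Big(\eta\,x|Z|F^+(s)+C_1^{\omega(s)}xe^{-c\sqrt{\log x}}\Big).$$
*Here $\omega(s)$ counts the prime factors of $s$. The constants $c,C_1>0$ and the implied constant do not depend on $\eta$.*

*Proof.* For $f=\Lambda$ the sum is $\mu(d)\psi(y)+O(d\log^2x)$, and the prime number theorem applies.

Let $f=d_\alpha$. We may assume $y\ge x^{1-\eta}$, since otherwise the divisor bound suffices. Let $\mathcal H$ be the Hankel contour that starts and ends at $-1/10$ and circles $0$ at radius $1/\log x$. The Selberg–Delange method [T, Chapter II.5] gives, for $Y\ge2$,
$$\sum_{n\le Y}d_\alpha(n)=\frac1{2\pi i}\int_{\mathcal H}\zeta(1+w)^\alpha\frac{Y^{1+w}}{1+w}\,dw+O\big(Ye^{-c\sqrt{\log Y}}\big). \tag{16}$$

Comparing Euler products shows that $d_\alpha c_d=d_\alpha*\xi_d$, where $\sum_j\xi_d(j)j^{-1-w}=F_d(w)$. Moreover,
$$\sum_j|\xi_d(j)|j^{-1}\le C_1^{\omega(d)},\qquad\sum_j|\xi_d(j)|j^{-9/10}\le C_1^{\omega(d)}d^{1/10}.$$
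Use (16) with $Y=y/j$ for $j\le x^{4/5}$. For $j>x^{4/5}$, both the sum and the integral in (16) are $\lessapprox x^{1/50}(x/j)^{9/10}$. Since $d\le x^{3/5}$, these $j$ contribute $\lessapprox x^{49/50}$. So, up to the second error term in the lemma, our sum equals
$$\frac y{2\pi i}\int_{\mathcal H}\frac{\zeta(1+w)^\alpha}{1+w}F_s(w)F_{p_1p_2}(w)\,y^w\,dw. \tag{17}$$

For $|w|\le1/10$ we have
$$F_p(w)=\alpha p^{-w}-1+O(p^{-4/5}),\qquad F_p'(w)\ll p^{|w|}\log p .$$
Since $\alpha\ne1$, it follows that $|F_p(w)|\le F^+(p)p^{C_2|w|}$ for a constant $C_2\ge1$. Differentiating the product gives
$$F_s(w)-F(s)\ll|w|(\log s)\,s^{C_2|w|}F^+(s).$$
On $\mathcal H$ we have $s^{C_2|w|}|F_{p_1p_2}(w)y^w|\ll x^{-|w|/4}$. Replacing $F_s(w)$ by $F(s)$ in (17) therefore costs
$$\ll xF^+(s)\log s\int_{\mathcal H}|w|^{1-\Re\alpha}x^{-|w|/4}|dw|\ll\eta\,x|Z|F^+(s).$$

With a smaller error, replace $\zeta(1+w)^\alpha/(1+w)$ by $w^{-\alpha}$, and $F_{p_i}(w)$ by $\alpha p_i^{-w}-1$. Hankel's formula then evaluates (17), up to an admissible error, as
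$$\frac{yF(s)}{\Gamma(\alpha)}\Big(\alpha^2\log^{\alpha-1}\frac y{p_1p_2}-\alpha\log^{\alpha-1}\frac y{p_1}-\alpha\log^{\alpha-1}\frac y{p_2}+\log^{\alpha-1}y\Big).$$
Put $u=\log p_1/\log D$. The logarithms of $y,p_1,p_2$ to base $x$ are $1$, $u\theta$ and $(1-u)\theta$, each up to $O(\eta)$. So the last expression is $yZF(s)(A(m)+O(\eta))$. ∎

### Proof of Theorems 1 and 2

For each $h\le H$, apply Lemma 8 with $D=D_h$, and put $\lambda^h_d=\mathbf 1_{(d,h)=1}\lambda_d$. Since $D_h^{-\varepsilon}\ge x^{-3\varepsilon/5}$, property (B2) shows that $\lambda^h$ is $x^{5\eta}P$-balanced when $\eta$ is small.

The standard estimate for logarithmic sums of nonnegative multiplicative functions gives
$$\sum_{s\le H}\frac{\mu^2(s)|F(s)|^2\varphi(s)}{s^2}\asymp\sum_{s\le H}\frac{\mu^2(s)F^+(s)^2}s\asymp(\log H)^\beta, \tag{18}$$
with constants independent of $\eta$.

**Upper bound for $\mathcal N$.** For $m\asymp D/s$ we have $\varpi(m)\ll\log x$, and $\sum_{m\asymp D/s}|\varpi(m)|\ll D/s$. Representations in (11) are unique, so (18) and Lemma 8 give $\|\lambda^h\|^2\ll D_h(\log x)^{1+\beta}$. Thus Proposition 7 applies, and
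$$\mathcal N\ll\frac xQ(\log x)^{2+\beta}. \tag{19}$$

**Lower bound for $\mathcal M$.** By (8), $G_h(d)\lessapprox x$. By Lemma 8 and Cauchy–Schwarz, replacing $\lambda$ by $\lambda^\circ$ changes $\mathcal M$ by $\lessapprox x^{1-\varepsilon^2/8}$.

Put $\Omega^*(y)=\int_0^1\Omega\big(u/(100y)\big)\,du$. For $1\le y\le2$ we have $\Re\,\Omega^*(y)>0$, since all phases in this integral lie in $[0,2\pi/50]$. Hence
$$c_W:=\int W(y)\Omega^*(y)\frac{dy}y\ne0 .$$
By Lemma 9 and partial summation,
$$G_h(sm)=xZF(s)A(m)\,\Omega^*(sm/D_h),$$
up to the error term of that lemma. The prime number theorem gives, uniformly for $s,h\le H$,
$$\sum_m\frac{\varpi(m)A(m)}m\,W\Big(\frac{sm}{D_h}\Big)\Omega^*\Big(\frac{sm}{D_h}\Big)=c_W\Delta+o(1).$$
Here $\Delta=2$ for $f=\Lambda$, and $\Delta=-\alpha\int\Xi k$ for $f=d_\alpha$. By (15), $|\Delta|\gg1$ in both cases. Therefore
$$\frac{\mathcal M}{xZ}=\sum_{\substack{h,s\le H\\(h,s)=1}}\frac{\mu^2(s)}{hs}\Big(c_W\Delta|F(s)|^2+O\big(\eta F^+(s)^2\big)\Big)+o(1),$$
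with an implied constant independent of $\eta$.

We have $\sum_{h\le H,\,(h,s)=1}1/h\ge(\varphi(s)/s)\log H$. By (18), the main term has modulus $\gg(\log H)^{1+\beta}$, while the error is $O(\eta(\log H)^{1+\beta})$. Fixing $\eta$ sufficiently small gives
$$|\mathcal M|\gg x|Z|(\log x)^{1+\beta}.$$

**Conclusion.** Proposition 7 and (19) now yield
$$\mathbf V\gg Qx\,|Z|^2(\log x)^\beta .$$
For $f=d_\alpha$ the power of $\log x$ is $2\Re\alpha-2+|\alpha-1|^2=|\alpha|^2-1$, which proves Theorem 2. For $f=\Lambda$ the power is $1$. The non-reduced classes contribute only $O(\log^4x)$ to each $V(x,q;\Lambda)$, which proves Theorem 1. ∎
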